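\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}
\begin{document}

\title[A universal arithmetic removal lemma]{A universal arithmetic removal lemma in cyclic groups, with applications}
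\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The arithmetic removal lemma says that if $k\geq 3$ subsets of an abelian group of order $N$ have fewer than $\delta N^{k-1}$ zero-sum $k$-tuples, then these can all be destroyed by deleting $\epsilon N$ elements from each set. In cyclic groups the best bound for $1/\delta$, due to Fox, has been a tower of twos of height $O(\log(1/\epsilon))$.

We show that the height may be taken to be $o(\log(1/\epsilon))$. In particular a tricoloured sum-free set in $\Z/N\Z$ has size at most $Ne^{-\omega(\log^* N)}$, and there is a similar gain in the structure theorem for almost sum-free sets of integers.

The main ingredient is a removal lemma in which the elements deleted from a set depend on that set alone. Every $A\subseteq \Z/N\Z$ has a subset $A^{\circ}$ with $|A\setminus A^{\circ}|\leq\epsilon N$ such that, for all $A_1,\dots,A_k$, every element of $A_1^{\circ}+\dots+A_k^{\circ}$ is a popular sum of $A_1,\dots,A_k$. We prove this by applying the polynomial method, over a very large prime field, to a limit object.
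\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $G$ be an abelian group of order $N$ and let $A_1,\dots,A_k\subseteq G$. An element of $A_1\times\dots\times A_k$ is a \emph{zero-sum $k$-tuple} if its coordinates add up to zero. Green \cite{Gre} introduced his arithmetic regularity lemma largely in order to prove the following.

\begin{proposition}[Arithmetic removal lemma]\label{prop1.1}
For $k\geq 3$ and $\epsilon>0$ there is $\delta=\delta(k,\epsilon)>0$ with the following property. If $A_1\times\dots\times A_k$ contains fewer than $\delta N^{k-1}$ zero-sum $k$-tuples, then they can all be destroyed by removing at most $\epsilon N$ elements from each $A_i$.
\end{proposition}

Let $W(t)$ denote a tower of twos of height $\lceil t\rceil$, and let $\log^* x$ be the least integer $t$ with $W(t)\geq x$. Green's argument bounds $1/\delta$ by $W(\epsilon^{-O_k(1)})$. He suggested that the truth is much smaller, and observed that Behrend's construction \cite{Beh} rules out a polynomial bound in cyclic groups. Kr\'al', Serra and Vena \cite{KSV} derived Proposition \ref{prop1.1} from the removal lemma for graphs, and in combination with Fox's proof of the latter \cite{Fox} this gives
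\begin{equation}\label{eq1.1}
1/\delta\;\leq\; W\big(O_k(\log(1/\epsilon))\big).
\end{equation}
Hatami, Sachdeva and Tulsiani \cite{HST} found a Fourier-analytic proof of \eqref{eq1.1} for triples in $(\Z/2\Z)^n$.

In $(\Z/p\Z)^n$ with $p$ fixed the problem has since been solved. Building on the polynomial method of \cite{CLP,EG,BCC}, Fox and Lov\'asz \cite{FL} obtained a polynomial bound for $k=3$, and Fox, Lov\'asz and Sauermann \cite{FLS} did so for all $k$. These arguments give nothing in a cyclic group of prime order. Nor have the methods of Kelley and Meka \cite{KM} for Roth's theorem been extended to the removal lemma. As far as we know \eqref{eq1.1} has remained the best bound for cyclic groups and for the integers; see \cite{Aar,Pel} for discussions. Our main result is that it is not sharp.

\begin{theorem}\label{thm1.2}
Let $k\geq 3$ and $c>0$, and suppose that $\epsilon>0$ is sufficiently small in terms of $k$ and $c$. Then Proposition \ref{prop1.1} holds in every cyclic group with
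\[ 1/\delta\;=\;W\big(c\log(1/\epsilon)\big). \]
\end{theorem}

Two consequences follow at once. The first sharpens Green's structure theorem for almost sum-free sets \cite[Corollary 1.6]{Gre}.

\begin{corollary}\label{cor1.3}
Let $K>0$, and let $\delta>0$ be sufficiently small in terms of $K$. If $A\subseteq\{1,\dots,N\}$ contains at most $\delta N^2$ triples with $x+y=z$, then $A$ can be made sum-free by removing at most $e^{-K\log^*(1/\delta)}N$ elements.
\end{corollary}

A \emph{tricoloured sum-free set} of size $m$ is a family of triples $(x_i,y_i,z_i)$, $1\leq i\leq m$, such that $x_i+y_j+z_l=0$ precisely when $i=j=l$.

\begin{corollary}\label{cor1.4}
Let $K>0$, and let $N$ be sufficiently large in terms of $K$. Then every tricoloured sum-free set in $\Z/N\Z$ has size at most $e^{-K\log^*N}N$.
\end{corollary}

The bound \eqref{eq1.1} gives these statements only for one fixed value of $K$. We should say plainly that Theorem \ref{thm1.2} does not eliminate the tower, and that the proof uses a compactness argument which gives no rate for the saving. The gap to Behrend's example is still enormous.

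Theorem \ref{thm1.2} comes from a qualitative strengthening of Proposition \ref{prop1.1}, which we call \emph{universal} because the elements to be removed from a set are chosen without looking at the other sets.

\begin{theorem}[Universal removal lemma]\label{thm1.5}
For $k\geq 3$ and $\epsilon>0$ there is $\delta>0$ with the following property. For every $N$ one can assign to each $A\subseteq\Z/N\Z$ a subset $A^{\circ}\subseteq A$ with $|A\setminus A^{\circ}|\leq\epsilon N$ in such a way that, for all $A_1,\dots,A_k\subseteq\Z/N\Z$, every element of $A_1^{\circ}+\dots+A_k^{\circ}$ has at least $\delta N^{k-1}$ representations as $a_1+\dots+a_k$ with $a_i\in A_i$.
\end{theorem}

For \emph{given} sets, it is a known consequence of Proposition \ref{prop1.1} that deleting a few elements makes all sums popular (see for instance \cite{Sha}). There the deleted elements depend on all of the sets, because a single regular partition has to serve for all of them. The points of $A^{\circ}$ behave instead like Lebesgue density points of $A$.

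Here is why universality saves height. Fox's argument runs through a sequence of scales, each exponentially finer than the last, and measures the entropy of the sets at each scale. The total entropy is $O(\log(1/\epsilon))$, and one finds many zero-sums as soon as it increases by less than a certain small constant from one scale to the next. Suppose that it increases by at most $h$, where $h$ is any constant, however large. Then inside a cell at the coarser scale each set looks like a set of density $e^{-O(h)}$, and one would like to apply the removal lemma to these local sets. Each cell takes part in a huge number of $k$-tuples of cells, so this is useless unless the same elements can be removed for all of them. Theorem \ref{thm1.5} provides exactly that, and $O(h^{-1}\log(1/\epsilon))$ scales then suffice.

The proof of Theorem \ref{thm1.5} occupies \S\S\ref{sec2}--\ref{sec7}, and is outlined in \S\ref{sec3}. The other results are deduced in \S\ref{sec8}.

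Our notation is as follows. Compact abelian groups, finite ones included, carry Haar probability measure. Thus $f*g(x)=\int f(y)g(x-y)\,dy$, and $1_{A_1}*\dots*1_{A_k}(x)$ is the number of representations of $x$ divided by $|G|^{k-1}$. Characters take values in the unit circle $\T$, but dual groups are written additively. We put $\widehat f(\xi)=\int f\overline{\xi}$, and call the support of $\widehat f$ the \emph{spectrum} of $f$. If $\Lambda$ is a subgroup of the dual group then $f_{\Lambda}=\sum_{\xi\in\Lambda}\widehat f(\xi)\xi$ is the average of $f$ over cosets of the annihilator of $\Lambda$. Logarithms are natural.

\section{A study of the group $(\Z/p\Z)^n$}\label{sec2}

In $\F_p^n$ a weak form of universality can be read off from the polynomial method. We record it here, with bounds which do not depend on $p$.

For $d\geq 0$ let $\mathcal{P}_d$ be the space of functions $\F_p^n\to\F_p$ given by polynomials of total degree at most $d$. It is invariant under translation. For $a\in\F_p^n$ let $\ev_a$ be the linear functional on $\mathcal{P}_d$ given by evaluation at $a$. The \emph{closure} $\cl_d(Y)$ of a set $Y\subseteq\F_p^n$ is the set of $a$ for which $\ev_a$ lies in the span of the $\ev_b$, $b\in Y$. Thus $a\notin\cl_d(Y)$ if and only if some member of $\mathcal{P}_d$ vanishes on $Y$ but not at $a$.

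\begin{definition}\label{def2.1}
A point $a\in Y$ is \emph{redundant} in $Y$ if $a\in\cl_d(Y\setminus\{a\})$ for $d=\frac25n(p-1)$.
\end{definition}

\begin{lemma}\label{lem2.2}
At most $e^{-n/50}p^n$ points of $Y$ fail to be redundant.
\end{lemma}

\begin{proof}
The functionals $\ev_a$ at these points are linearly independent, so there are at most $\dim\mathcal{P}_d$ of them. This dimension is $p^n$ times the probability that a sum of $n$ independent uniform elements of $\{0,\dots,p-1\}$ is at most $\frac25n(p-1)$. By Hoeffding's inequality that probability is at most $e^{-n/50}$.
\end{proof}

\begin{lemma}\label{lem2.3}
Let $k\geq 3$, and suppose that $0$ is a redundant point of each of $Y_1,\dots,Y_k\subseteq\F_p^n$. Let $Q_1,\dots,Q_k$ be polynomials of degree at most $\frac1{15}n(p-1)$ which do not vanish at $0$. Then there are $a_i\in Y_i$, not all zero, such that $a_1+\dots+a_k=0$ and $Q_i(a_i)\neq 0$ for every $i$.
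\end{lemma}

\begin{proof}
By redundancy there is $\phi_i:\F_p^n\to\F_p$, supported on $Y_i$, with $\phi_i(0)=1$ and $\sum_a\phi_i(a)R(a)=0$ whenever $\deg R\leq\frac25n(p-1)$. Hence $\sum_a\phi_i(a)Q_i(a)R(a)=0$ whenever $\deg R\leq\frac13n(p-1)$. The indicator function of the equation $a_1+\dots+a_k=0$ is
\[ \prod_{j=1}^n\big(1-(a_{1j}+\dots+a_{kj})^{p-1}\big), \]
and each of its monomials has degree at most $\frac13n(p-1)$ in one of the vectors $a_i$. It follows that
\[ \sum_{a_1+\dots+a_k=0}\;\prod_{i=1}^k\phi_i(a_i)Q_i(a_i)\;=\;0. \]
The term with $a_1=\dots=a_k=0$ is nonzero, so some other term is nonzero too.
\end{proof}

Take every $Q_i$ equal to $1$ and translate. We see that any sum of redundant points of $Y_1,\dots,Y_k$ has a second representation, and the exceptional points of $Y_i$ depend only on $Y_i$. This is a pointwise reading of the argument of \cite{CLP,EG,BCC}, close to Petrov's version \cite{Pet}. Spending spare degree on an auxiliary polynomial is a device which also appears in \cite{CFP}.

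\section{The treatment of cyclic groups -- introduction}\label{sec3}

This section is for motivation only. Suppose that $x_i\in A_i\subseteq\Z/N\Z$, and that we want many representations of $x_1+\dots+x_k$. Up to a Fourier-uniform term, $1_{A_i}$ is a trigonometric polynomial $g_i$ plus an error which is small in $L^1$. The frequencies of $g_1,\dots,g_k$ together cut the group into cells. If the $i$th error is small on the cell containing $x_i$, for each $i$, then counting is easy.

In the usual removal lemma one simply deletes the bad cells. We cannot, because the cells depend on the other sets, and these may be chosen after $x_i$. The difficulty is real. For example, the set $R\subseteq(\Z/2\Z)^n$ of vectors with more than $n/2+10\sqrt n$ ones is tiny. Yet almost every $x$ lies in a coset which is almost entirely contained in $R$, namely the set of vectors having a one wherever $x$ does. Independent characters produce the same effect in $\Z/N\Z$.

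We therefore move to other cells. After passing to a limit (\S\ref{sec5}) the frequencies involved define a torus, and a torus contains many copies of $\F_p^n$. We take a random copy through each $x_i$, and use Lemma \ref{lem2.3} to find another $k$-tuple with the same sum at which all the $g_i$ are large. It remains to ensure that the new points avoid the bad cells. A union bound is hopeless, as $p$ must be chosen after the $g_i$, and so $p^n$ is much larger than the reciprocal of the error. Instead we make $Q_i$ vanish on the bad cells.

For a small set which depends only on $A_i$, such a polynomial exists with high probability, uniformly in $p$. The bad cells depend on the other sets as well, but each of them meets one such set in positive proportion. This gives a \emph{random} polynomial which vanishes at any given bad point with probability bounded below. The Frobenius map turns it into a single polynomial vanishing at all of them, at a cost in degree which is again independent of $p$.

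\section{Properties of polynomials of low degree}\label{sec4}

The first lemma is due to Nie and Wang \cite{NW}. We include a short proof.

\begin{lemma}\label{lem4.1}
If $1\leq D\leq p-1$ is an integer and $Z\subseteq\F_p^n$, then $|\cl_D(Z)|\leq n!\,(p/D)^n|Z|$.
\end{lemma}

\begin{proof}
Choose $B\subseteq\F_p^n$ so that the $\ev_b$, $b\in B$, form a basis for the dual of $\mathcal{P}_D$. Then $|B|=\binom{D+n}{n}\geq D^n/n!$, and every translate of $B$ also gives a basis. Some translate meets $\cl_D(Z)$ in at least $|B||\cl_D(Z)|p^{-n}$ points. The corresponding functionals are independent and lie in a space of dimension at most $|Z|$.
\end{proof}

The second trades vanishing to high order for vanishing in low degree. Inequalities of this kind go back to Waldschmidt \cite{Wal} and Skoda, and the use of Frobenius powers to prove them is familiar from the work of Hochster and Huneke \cite{HH}. It matters for us that non-vanishing at the origin survives.

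\begin{lemma}\label{lem4.2}
Let $0<\eta\leq1$ and $B\subseteq\F_p^n$. Let $R_1,\dots,R_L\in\F_p[X_1,\dots,X_n]$ be polynomials of degree at most $D$, not necessarily distinct, none of which vanishes at $0$. Suppose that each point of $B$ is a zero of at least $\eta L$ of them. Then there is a polynomial $Q$ of degree at most $2nD/\eta$ which vanishes on $B$ but not at $0$.
\end{lemma}

\begin{proof}
Take a power $q\geq L$ of $p$, and an integer $m$ with $nq\leq m\eta L\leq 2nq$. The polynomial $R=(R_1\cdots R_L)^m$ has degree at most $2nqD/\eta$ and vanishes to order at least $nq$ at each point of $B$. Sorting monomials by their exponents modulo $q$, write
\[ R\;=\;\sum_{\alpha\in\{0,\dots,q-1\}^n}X^{\alpha}\,Q_{\alpha}(X_1^q,\dots,X_n^q), \]
and let $Q=Q_0$. Then $\deg Q\leq q^{-1}\deg R$ and $Q(0)=R(0)\neq0$.

Let $a\in B$. In a monomial of degree at least $nq$ in the $X_j-a_j$, some exponent is at least $q$. So $R$ lies in the ideal generated by the polynomials $(X_j-a_j)^q=X_j^q-a_j$. Modulo this ideal we have $R\equiv\sum_{\alpha}Q_{\alpha}(a)X^{\alpha}$, and the $X^{\alpha}$ form a basis of the quotient ring. Hence $Q(a)=0$.
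\end{proof}

\section{Passing to a limit}\label{sec5}

We shall prove Theorem \ref{thm1.5} in the following form.

\begin{theorem}\label{thm5.1}
For $k\geq3$ and $\epsilon>0$ there are $\delta>0$ and $P_0$ with the following property. Let $G=(\Z/P\Z)^d$, where $P\geq P_0$ is prime and $d\geq 1$. Then one can assign to each $A\subseteq G$ a subset $A^{\circ}\subseteq A$ with $|A\setminus A^{\circ}|\leq\epsilon|G|$ so that
\[ 1_{A_1}*\dots*1_{A_k}(x_1+\dots+x_k)\;\geq\;\delta\qquad\text{whenever } x_i\in A_i^{\circ}\text{ for all }i. \]
\end{theorem}

In this section we convert a sequence of counterexamples into a single object. We use the Fourier-analytic limits of Szegedy \cite{Sze}, except that we need a random limit with marked points. Let $\ZZ$ be the free abelian group on generators $e_1,e_2,\dots$, whose dual is $\T^{\mathbb{N}}$.

\begin{definition}[Profiles and systems]\label{def5.2}
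A \emph{profile} $\omega$ consists of a subgroup $K_{\omega}\leq\ZZ$ and a measurable function $f_{\omega}:X_{\omega}\to[0,1]$, defined up to null sets, where $X_{\omega}\leq\T^{\mathbb{N}}$ is the dual of $M_{\omega}=\ZZ/K_{\omega}$.

A \emph{system} consists of a subgroup $K\leq\ZZ^k$, profiles $\omega_1,\dots,\omega_k$ whose subgroups are the intersections of $K$ with the $k$ summands, and points $x_i\in X_{\omega_i}$.
\end{definition}

Given a system we write $M=\ZZ^k/K$ and let $X$ be its dual. We abbreviate the subscript $\omega_i$ to $i$. Each $M_i$ is a subgroup of $M$, so $X_i$ is a quotient of $X$ and $f_i$ may be regarded as a function on $X$. The \emph{count} of the system is
\[ T\;=\;\sum_{\xi\in M_1\cap\dots\cap M_k}\;\prod_{i=1}^k\widehat{f_i}(\xi)\,\xi(x_i). \]
This series converges absolutely. If the $x_i$ are lifted to $X$ in any way, then $T$ is the value of the continuous function $f_1*\dots*f_k$ at the sum of the lifts. We call a profile or a system \emph{torsion-free} if $M_\omega$ or $M$, respectively, is so.

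A profile is determined by two functions on $\ZZ$, the indicator of $K_{\omega}$ and $c_{\omega}(r)=\widehat{f_{\omega}}(r+K_{\omega})$. We give profiles the topology of pointwise convergence of these functions. By Bochner's theorem, a $K_{\omega}$-periodic function $c$ arises from some $f_{\omega}$ if and only if $c$ and $1_{K_{\omega}}-c$ are both positive definite. These are closed conditions, so the profiles form a compact metrisable space. The same then holds for systems, where we use pointwise convergence of $1_K$ as well.

\begin{definition}\label{def5.3}
A random system is \emph{dominated} if it is almost surely torsion-free and there are a constant $C\geq1$ and a probability measure $\pi$ on torsion-free profiles such that
\begin{equation}\label{eq5.1}
\E\,\Phi(\omega_i,x_i)\;\leq\;C\int\!\!\int_{X_{\omega}}\Phi(\omega,x)f_{\omega}(x)\,dx\,d\pi(\omega)
\end{equation}
for each $i$ and each Borel function $\Phi\geq0$.
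\end{definition}

\begin{proposition}\label{prop5.4}
If Theorem \ref{thm5.1} fails for some $k\geq 3$ and $\epsilon\in(0,1)$, then there is a dominated random system with $T=0$ almost surely.
\end{proposition}

\begin{proof}
For each $m$ there is a group $G=(\Z/P\Z)^d$, with $P\geq m$, in which the conclusion fails for $\delta=1/m$. Consider pairs $(A,x)$ with $x\in A\subseteq G$, and call a $k$-tuple of such pairs \emph{poor} if $1_{A_1}*\dots*1_{A_k}(x_1+\dots+x_k)<1/m$. Let $t$ be minimal such that there are weights $w(A,x)\geq0$ with
\[ \sum_{i=1}^kw(A_i,x_i)\geq1\ \text{ for all poor tuples},\qquad \frac1{|G|}\sum_{x\in A}w(A,x)\leq t\ \text{ for all }A. \]
We have $t>\epsilon/k$, since otherwise the sets $A^{\circ}=\{x\in A:w(A,x)<1/k\}$ would satisfy the conclusion. By linear programming duality there are a probability distribution $\pi_m$ on subsets of $G$ and nonnegative weights on the poor tuples, with sum $t$, such that the tuples with $i$th entry $(A,x)$ have total weight at most $\pi_m(A)/|G|$. Normalising, we get a random poor tuple with
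\begin{equation}\label{eq5.2}
\Prob(A_i=A,\;x_i=x)\;\leq\;\frac k{\epsilon}\cdot\frac{\pi_m(A)1_A(x)}{|G|}.
\end{equation}

For each $A\subseteq G$, list the characters of $G$ as $\xi_1,\dots,\xi_{|G|}$ in non-increasing order of $|\widehat{1_A}|$, and put $\xi_j=0$ for $j>|G|$. The homomorphism $e_j\mapsto\xi_j$ identifies the dual of $G$ with a quotient of $\ZZ$, and so turns $1_A$ into a profile. Adding $k$ such homomorphisms gives a map on $\ZZ^k$, whose kernel we take as $K$. In this way the random poor tuple becomes a random system with $0\leq T<1/m$. By \eqref{eq5.2} it satisfies \eqref{eq5.1} with $C=k/\epsilon$ and with $\pi_m$, now viewed as a measure on profiles, in place of $\pi$.

Pass to a subsequence along which the laws of these systems converge weakly and $\pi_m$ converges weakly to some $\pi$. The measure $f_{\omega}\,dx$ on $\T^{\mathbb{N}}$ has Fourier coefficients $c_{\omega}$, and so depends continuously on $\omega$. Therefore \eqref{eq5.1} passes to the limit for continuous $\Phi\geq 0$, and hence holds for all Borel $\Phi\geq0$. A closed condition which holds for all large $m$ holds almost surely in the limit. For fixed $l\geq1$ and $r$, the implication $lr\in K\Rightarrow r\in K$ is such a condition, because $P\to\infty$. So the limit system is torsion-free, and in the same way $\pi$ is concentrated on torsion-free profiles.

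Finally, fix $J$. The following conditions are closed, and by Parseval's identity they hold for large $m$: the elements $e_1,\dots,e_J$ are distinct modulo $K_i$, and $|c_i(r)|\leq J^{-1/2}$ unless $r$ is congruent modulo $K_i$ to one of them. Let
\[ T_J\;=\;\sum\;\prod_{i=1}^kc_i(e_{j_i})\,e_{j_i}(x_i), \]
the sum being over those $j_1,\dots,j_k\leq J$ for which the elements $e_{j_i}\in M_i$ all coincide in $M$. This is a continuous function of the system. Under the conditions just stated, each term of $T$ missing from $T_J$ has a factor of modulus at most $J^{-1/2}$. Applying Cauchy--Schwarz and Parseval to two of the other factors gives $|T-T_J|\leq kJ^{-1/2}$. Thus $\E|T_J|\leq kJ^{-1/2}+1/m$ before the limit, and $\E|T|\leq2kJ^{-1/2}$ in the limit. As $J$ is arbitrary, the result follows.
\end{proof}

\section{The counting lemma}\label{sec6}

Let $M$ be a countable torsion-free abelian group with dual $X$. A subgroup $\Lambda\leq M$ is \emph{pure} if $M/\Lambda$ is torsion-free. The \emph{pure closure} of a subset of $M$ is the smallest pure subgroup containing it.

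For $m\geq1$ and $s\in\Q^r$, put $\varphi_m(s)=\prod_{j}\max(1-|s_j|/m,0)$ if $m!\,s\in\Z^r$, and $\varphi_m(s)=0$ otherwise. These are the coefficients of a Fej\'er kernel for the subgroup $\frac1{m!}\Z^r$. So $\varphi_m$ is even, positive definite and finitely supported, and $\varphi_m\to1$ pointwise.

\begin{definition}[Frames]\label{def6.1}
A \emph{frame} in $M$ is an injective homomorphism $\tau:\Lambda\to\Q^r$, where $\Lambda$ is a pure subgroup of $M$. We put
\[ \nu_{\tau,m}=\sum_{\xi\in\Lambda}\varphi_m(\tau\xi)\,\xi,\qquad\kappa_{\tau,m}=\nu_{\tau,m}*\nu_{\tau,m}. \]
\end{definition}

Both are even, nonnegative trigonometric polynomials on $X$ with integral $1$. We need three properties, all visible on the Fourier side.
\begin{enumerate}
\item[(i)] If $u\in L^2(X)$ then $u*\kappa_{\tau,m}\to u_{\Lambda}$ in $L^2$ as $m\to\infty$.
\item[(ii)] If $u$ has spectrum in a subgroup $M_0$, then $u*\kappa_{\tau,m}$ depends only on the restriction of $\tau$ to $\Lambda\cap M_0$. This restriction is a frame in $M_0$.
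\item[(iii)] If $g$ is a trigonometric polynomial with spectrum in $\Lambda$, then
\[ \sup_y\int|g(y+z)-g(y)|\,\kappa_{\tau,m}(z)\,dz\;\leq\;\sum_{\xi}|\widehat g(\xi)|\big(2-2\varphi_m(\tau\xi)^2\big)^{1/2}, \]
which tends to $0$ as $m\to\infty$.
\end{enumerate}

\begin{proposition}[Counting lemma]\label{prop6.2}
Let $f_1,\dots,f_k:X\to[0,1]$ be measurable, let $y_1,\dots,y_k\in X$ and $\sigma\in(0,1]$, and let $\kappa=\kappa_{\tau,m}$ for some frame $\tau$. Let $I\subseteq\{1,\dots,k\}$ have at least two elements. Suppose that for each $i\in I$ there is $\alpha_i\in[\sigma,1]$ with
\[ \int|f_i(y_i+z)-\alpha_i|\,\kappa(z)\,dz\;<\;\sigma^k/k, \]
and that for each $i\notin I$ the point $y_i$ lies in the support of the measure $f_i\,dx$. Then $f_1*\dots*f_k(y_1+\dots+y_k)>0$.
\end{proposition}

\begin{proof}
We may suppose that $I=\{1,\dots,l\}$. Let $z_1,\dots,z_l$ be independent with density $\nu_{\tau,m}$, and put $w_i=z_i-z_{i+1}$, with indices modulo $l$. Each $w_i$ has density $\kappa$, so
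\[ \E\prod_{i=1}^lf_i(y_i+w_i)\;\geq\;\prod_{i=1}^l\alpha_i-\sum_{i=1}^l\E|f_i(y_i+w_i)-\alpha_i|\;>\;0. \]
The law of $(w_1,\dots,w_l)$ has bounded density with respect to Haar measure on the group of zero-sum $l$-tuples. Hence $f_1*\dots*f_l$ is positive at $y_1+\dots+y_l$. It is continuous, since $l\geq2$, and is therefore positive nearby. If $l<k$, then $y_{l+1}+\dots+y_k$ lies in the support of the convolution of the measures $f_i\,dx$ with $i>l$, and the result follows.
\end{proof}

\section{The universal removal lemma}\label{sec7}

In view of Proposition \ref{prop5.4}, Theorem \ref{thm5.1} is a consequence of the following.

\begin{proposition}\label{prop7.1}
If $k\geq3$, then every dominated random system has $\Prob(T>0)>0$.
\end{proposition}

\begin{proof}
Let $C$ and $\pi$ be as in Definition \ref{def5.3}. Put
\[ \beta=\frac1{8k},\qquad\sigma=\frac{\beta}{C},\qquad\lambda=\frac{\sigma^k}{2k},\qquad\eta=\frac{\lambda}8. \]
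Choose $n$ with $Ce^{-n/50}\leq\beta$, and then $\gamma>0$ so small that
\begin{equation}\label{eq7.1}
C\gamma\leq\beta\qquad\text{and}\qquad C\,n!\,(60/\eta)^n\cdot12\gamma/\lambda\;\leq\;\beta\eta.
\end{equation}
The point of the argument is that $n$ and $\gamma$ are fixed before the prime $p$ is chosen.

All choices which depend on a profile or a system will be made from countable lists, by taking the first entry that works; trigonometric polynomials are chosen with coefficients in $\Q(\sqrt{-1})$. Haar measure on $X_{\omega}$ varies continuously with $\omega$, and $f_{\omega}$ is the $L^2$ limit of partial Fourier sums whose coefficients are Borel in $\omega$. So all the quantities and events below are Borel.

\emph{Step 1: the structured parts.} For each torsion-free profile $\omega$, choose a trigonometric polynomial $g_{\omega}:X_{\omega}\to[0,1]$ such that $u_{\omega}=|f_{\omega}-g_{\omega}|$ has integral less than $\gamma$. By \eqref{eq5.1},
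\begin{equation}\label{eq7.2}
\Prob\big(g_i(x_i)<\sigma\big)\;\leq\;C(\sigma+\gamma)\;\leq\;2\beta.
\end{equation}
Given the system, let $\Lambda\leq M$ be the pure closure of the union of the spectra of $g_1,\dots,g_k$. It has finite rank, so we may choose a frame $\tau:\Lambda\to\Q^r$. Let $\tau_i$ be its restriction to $\Lambda_i=\Lambda\cap M_i$.

The frame $\tau_i$ depends on the whole system, but it can be described by finite data. Define a \emph{type} to be a finite list of elements $r_1,\dots,r_l\in\ZZ$ together with linearly independent vectors $s_1,\dots,s_l$ in some $\Q^r$. If the $r_j$ are independent in $M_{\omega}$, then the type defines a frame in $M_{\omega}$, whose domain is the pure closure of the $r_j$ and which sends $r_j$ to $s_j$. Every $\tau_i$ arises in this way, and there are only countably many types. So there is a finite nonempty set $\mathcal{T}$ of types such that
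\begin{equation}\label{eq7.3}
\Prob(\tau_i\notin\mathcal{T}_{\omega_i})\;\leq\;\beta\qquad\text{for each }i,
\end{equation}
where $\mathcal{T}_{\omega}$ is the set of frames in $M_{\omega}$ defined by members of $\mathcal{T}$.

\emph{Step 2: an exceptional set depending on one profile.} For each $\omega$ choose a trigonometric polynomial $v_{\omega}:X_{\omega}\to[0,1]$ with $\|u_{\omega}-v_{\omega}\|_1<\gamma/|\mathcal{T}|$. In particular $\int v_{\omega}<2\gamma$. For a frame $\rho\in\mathcal{T}_{\omega}$ with domain $\Lambda_{\rho}$, put
\[ \Delta_{\omega,\rho}\;=\;\big|u_{\omega}*\kappa_{\rho,m}-(v_{\omega})_{\Lambda_{\rho}}\big|. \]
By property (i) of \S\ref{sec6}, the limit of $\|\Delta_{\omega,\rho}\|_1$ as $m\to\infty$ is less than $\gamma/|\mathcal{T}|$. Using dominated convergence and property (iii), we may therefore fix $m$ so large that
\begin{equation}\label{eq7.4}
\int\sum_{\rho\in\mathcal{T}_{\omega}}\|\Delta_{\omega,\rho}\|_1\,d\pi(\omega)\;\leq\;2\gamma
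\end{equation}
and, writing $\kappa=\kappa_{\tau,m}$,
\begin{equation}\label{eq7.5}
\Prob\Big(\sup_y\int|g_i(y+z)-g_i(y)|\,\kappa(z)\,dz>\lambda\Big)\;\leq\;\beta\qquad\text{for each }i.
\end{equation}
Now define
\[ H_{\omega}\;=\;\{v_{\omega}\geq\lambda/4\}\;\cup\bigcup_{\rho\in\mathcal{T}_{\omega}}\{\Delta_{\omega,\rho}\geq\lambda/2\}\;\subseteq\;X_{\omega}. \]
By Markov's inequality and \eqref{eq7.4}, the $\pi$-average of the Haar measure of $H_{\omega}$ is at most $12\gamma/\lambda$.

Let $M'_{\omega}\leq M_{\omega}$ be generated by the spectra of $g_{\omega}$, of $v_{\omega}$ and of the polynomials $u_{\omega}*\kappa_{\rho,m}$ with $\rho\in\mathcal{T}_{\omega}$. This group is finitely generated, and all the functions just listed, as well as the indicator of $H_{\omega}$, may be regarded as functions on its dual.

\emph{Step 3: a random copy of $\F_p^n$.} Given the system, put $M'=M'_1+\dots+M'_k$ and $\Lambda'=\Lambda\cap M'$. Both $M'$ and $M'/\Lambda'$ are free abelian groups of finite rank. Call a prime $p$ \emph{admissible} if
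\begin{enumerate}
\item[(a)] none of the groups $M'/M'_i$ has an element of order $p$;
\item[(b)] for each $i$, no element of the spectrum of $v_i$ outside $\Lambda$ lies in $\Lambda'+pM'$.
\end{enumerate}
For any one system all but finitely many primes are admissible. So we may fix a prime $p$ which is admissible with probability at least $1-\beta$, and which is so large that $D=\lfloor\eta(p-1)/30\rfloor$ is at least $\eta p/60$.

Given the system, let $\theta$ be a uniformly random element of $\Hom(M',\F_p^n)$. For $a\in\F_p^n$ let $t_a$ be the character $\xi\mapsto\exp(2\pi\sqrt{-1}\,a\cdot\theta(\xi)/p)$ of $M'$. The map $a\mapsto t_a$ is a homomorphism. Restricting $x_i$ and $t_a$ to $M'_i$, define
\[ Y_i=\{a\in\F_p^n:g_i(x_i+t_a)\geq\sigma\},\qquad Z_i=\{a\in\F_p^n:x_i+t_a\in H_i\}. \]
We claim that
\begin{align}
\Prob(p\text{ is admissible, }0\in Y_i\text{, and $0$ is not redundant in }Y_i)\;&\leq\;\beta,\label{eq7.6}\\
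\Prob(p\text{ is admissible and }0\in\cl_D(Z_i))\;&\leq\;\beta\eta.\label{eq7.7}
\end{align}
The sets $Y_i$ and $Z_i$ depend only on $\omega_i$, $x_i$ and the restriction of $\theta$ to $M'_i$. When $p$ is admissible, (a) shows that $M'_i/pM'_i$ embeds in $M'/pM'$, so this restriction is uniform on $\Hom(M'_i,\F_p^n)$. By \eqref{eq5.1}, each of the two probabilities is thus at most $C$ times the corresponding probability for the sets $Y,Z$ obtained when $\omega$ has law $\pi$, $x$ is Haar distributed and $\theta$ is uniform on $\Hom(M'_{\omega},\F_p^n)$.

In the latter experiment, replacing $x$ by $x+t_b$ preserves its distribution and translates $Y$ and $Z$ by $-b$. So the probability that the origin has either property is the expected proportion of points of $\F_p^n$ which have it. For the first property this is at most $e^{-n/50}$, by Lemma \ref{lem2.2}. For the second it is at most $n!(p/D)^n\cdot12\gamma/\lambda$, by Lemma \ref{lem4.1}. The claim now follows from the choice of $n$ and from \eqref{eq7.1}.

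\emph{Step 4: a polynomial vanishing on the bad cells.} Let $\mathcal{F}$ be the $\sigma$-algebra generated by the system and the restriction of $\theta$ to $\Lambda'$. By \eqref{eq7.7} and Markov's inequality,
\begin{equation}\label{eq7.8}
\Prob\big(p\text{ is admissible and }\Prob(0\in\cl_D(Z_i)\mid\mathcal{F})>\eta\big)\;\leq\;\beta.
\end{equation}
Suppose that $p$ is admissible, that $\tau_i\in\mathcal{T}_{\omega_i}$ and that $\Prob(0\in\cl_D(Z_i)\mid\mathcal{F})\leq\eta$. By property (ii) of \S\ref{sec6} we have $u_i*\kappa=u_i*\kappa_{\tau_i,m}$, and the spectrum of this polynomial lies in $M'_i\cap\Lambda'$. So the set
\[ B_i\;=\;\{a\in\F_p^n\setminus\{0\}:(u_i*\kappa)(x_i+t_a)\geq\lambda\} \]
is determined by $\mathcal{F}$. We claim that
\begin{equation}\label{eq7.9}
\Prob(a\in Z_i\mid\mathcal{F})\;\geq\;\lambda/4\qquad\text{for every }a\in B_i.
\end{equation}
The number $\Delta_{\omega_i,\tau_i}(x_i+t_a)$ is also determined by $\mathcal{F}$. If it is at least $\lambda/2$, then certainly $a\in Z_i$. If not, then $(v_i)_{\Lambda_i}(x_i+t_a)\geq\lambda/2$. Since $a\neq0$, the conditional distribution of $a\cdot\theta$ is uniform on a coset of $\Hom(M'/\Lambda',\F_p)$. By (b), every character in the spectrum of $v_i$ outside $\Lambda$ therefore has conditional mean zero at $x_i+t_a$. Thus
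\[ \E\big(v_i(x_i+t_a)\mid\mathcal{F}\big)\;=\;(v_i)_{\Lambda_i}(x_i+t_a)\;\geq\;\lambda/2. \]
As $v_i\leq1$, it follows that $v_i(x_i+t_a)\geq\lambda/4$ with conditional probability at least $\lambda/4$. This proves \eqref{eq7.9}.

Given $\mathcal{F}$, there are finitely many possible values of $\theta$, all equally likely. For each one with $0\notin\cl_D(Z_i)$, choose a polynomial of degree at most $D$ which vanishes on $Z_i$ but not at $0$. By \eqref{eq7.9}, each point of $B_i$ is a zero of a proportion at least $\lambda/4-\eta=\eta$ of these polynomials. Lemma \ref{lem4.2} now gives a polynomial $Q_i$ which vanishes on $B_i$ but not at $0$, and whose degree is at most
\[ 2nD/\eta\;\leq\;\tfrac1{15}n(p-1). \]

\emph{Step 5: conclusion.} Since $(6k+1)\beta<1$, there is a positive probability that $p$ is admissible and that none of the events in \eqref{eq7.2}, \eqref{eq7.3}, \eqref{eq7.5}, \eqref{eq7.6} and \eqref{eq7.8} occurs for any $i$. By \eqref{eq5.1} we may also assume that each $x_i$ lies in the support of $f_i\,dx$ on $X_i$. Lift each $x_i$ to $X$. The projection $X\to X_i$ is open, so the lift lies in the support of $f_i\,dx$ on $X$.

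Now $0$ is a redundant point of every $Y_i$, and we have the polynomials $Q_i$ of Step 4. By Lemma \ref{lem2.3} there are $a_i\in Y_i\setminus B_i$, not all zero, with $a_1+\dots+a_k=0$. The set $I=\{i:a_i\neq0\}$ has at least two elements. Extend each $t_{a_i}$ to a character $w_i$ of $M$, in such a way that $w_i=0$ for $i\notin I$ and $w_1+\dots+w_k=0$. (For all but one $i\in I$ take any extension, and let the sum determine the last.) Put $y_i=x_i+w_i$.

For $i\in I$ we have $g_i(y_i)\geq\sigma$, because $a_i\in Y_i$. Because $a_i$ is nonzero and not in $B_i$, we also have
\[ \int|f_i(y_i+z)-g_i(y_i)|\,\kappa(z)\,dz\;\leq\;(u_i*\kappa)(y_i)+\lambda\;<\;2\lambda\;=\;\sigma^k/k. \]
For $i\notin I$ we have $y_i=x_i$. The counting lemma applies, and gives
\[ T\;=\;f_1*\dots*f_k(y_1+\dots+y_k)\;>\;0.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.5}]
Apply Theorem \ref{thm5.1} with $\epsilon/2k$ in place of $\epsilon$. If $kN<P_0$ we may take $A^{\circ}=A$, after decreasing $\delta$. Otherwise take a prime $P$ with $kN<P\leq2kN$, and regard subsets of $\Z/N\Z$ as subsets of $\{0,\dots,N-1\}\subseteq\Z/P\Z$. Two sums of $k$ such elements which agree modulo $P$ are equal as integers, and so agree modulo $N$. The result follows from the case $d=1$ of Theorem \ref{thm5.1}.
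\end{proof}

\section{A shorter tower for sets with few zero-sums}\label{sec8}

We now carry out the plan described in the introduction, using only the statement of Theorem \ref{thm5.1}. As in Fox's proof \cite{Fox}, progress is measured by entropy. For a nonnegative function $F$ with mean $1$ on a finite set, write $\Ent F$ for the mean of $F\log F$. This is a nonnegative convex function of $F$.

\begin{proposition}\label{prop8.1}
For $k\geq3$ and $h\geq1$ there is $C_0=C_0(k,h)$ with the following property. Let $N$ be prime, let $A_1,\dots,A_k\subseteq G=\Z/N\Z$ and let $0<\epsilon\leq\frac12$. Suppose that there is a random zero-sum $k$-tuple $(x_1,\dots,x_k)\in A_1\times\dots\times A_k$ in which no $x_i$ takes any value with probability greater than $1/(\epsilon N)$. Then
\[ 1_{A_1}*\dots*1_{A_k}(0)\;\geq\;1/W\big(2kh^{-1}\log(1/\epsilon)+\log^*(1/\epsilon)+C_0\big). \]
\end{proposition}

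\begin{proof}
Put $d=k-1$ and $\epsilon_1=e^{-4(h+k)}$. Let $\delta_0$ and $P_0$ be given by Theorem \ref{thm5.1} with $\epsilon_1(2k)^{-d}$ in place of $\epsilon$. Fix a prime $P\geq\max(P_0,k,2d/\delta_0)$, let $L=\lfloor P/k\rfloor$, and let $S=\{0,\dots,L-1\}^d$. We regard $S$ both as a subset of $\Z^d$ and as a subset of $(\Z/P\Z)^d$. Then every $Y\subseteq S$ has a subset $Y^{\circ}$, supplied by Theorem \ref{thm5.1}, with $|Y\setminus Y^{\circ}|\leq\epsilon_1|S|$. Put $c_0=\frac1{16}\delta_0(4k)^{-k}$. All these quantities depend only on $k$ and $h$. We may assume that $N>d!\,P^d$, since there is always at least one zero-sum $k$-tuple.

Let $\mu_i(x)=N\,\Prob(x_i=x)$. This function has mean $1$ and satisfies $\mu_i\leq\epsilon^{-1}1_{A_i}$.

\emph{The scales.} Let $J=\lfloor kh^{-1}\log(1/\epsilon)\rfloor$. Starting from $B_0=G$ and $b_0=1$, define
\begin{gather*}
\eta_j=c_0\epsilon b_j^d,\qquad\rho_j=\frac{\eta_j}{kdP(J+1)},\qquad\Gamma_j=\{\xi:|\widehat{\mu_1}(\xi)|\geq\eta_j\},\\
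B_{j+1}=\{x:|\xi(x)-1|\leq\rho_j\text{ for all }\xi\in\Gamma_j\},\qquad b_{j+1}=(\rho_j/7)^{1/(\epsilon\eta_j^2)}.
\end{gather*}
Parseval's identity gives $|\Gamma_j|\leq1/(\epsilon\eta_j^2)$. The usual pigeonhole bound for Bohr sets \cite[Lemma 4.1]{Gre} says that $r$ characters simultaneously have argument at most $2\pi t$ in absolute value on at least $t^rN$ points. Hence $|B_j|\geq b_jN$. The numbers $b_j$, $\eta_j$ and $\rho_j$ decrease with $j$, and the sets $\Gamma_j$ increase.

Let $\psi_j$ be the density of $(s-s')\cdot q$, where $s,s'\in S$ and $q\in B_j^d$ are independent and uniform. Then $0\leq\widehat{\psi_j}\leq1$, and
\begin{equation}\label{eq8.1}
1-\widehat{\psi_l}(\xi)\;\leq\;dL\rho_j\;\leq\;\frac{\eta_j}{k(J+1)}\qquad\text{if }l>j\text{ and }\xi\in\Gamma_j.
\end{equation}
Put $F_{i,j}=\mu_i*\psi_j*\dots*\psi_J$ for $0\leq j\leq J$, and $F_{i,J+1}=\mu_i$. Each of these has entropy between $0$ and $\log(1/\epsilon)$. So there is $j\in\{0,\dots,J\}$, fixed from now on, such that
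\begin{equation}\label{eq8.2}
\sum_{i=1}^k\big(\Ent F_{i,j+1}-\Ent F_{i,j}\big)\;\leq\;h.
\end{equation}
Write $F_i=F_{i,j+1}$. There is a random zero-sum $k$-tuple $(y_1,\dots,y_k)$ in which $y_i$ has density $F_i$. To construct it, choose independently for each $l$ with $j<l\leq J$ uniform elements $q'\in B_l^d$ and $s'_1,\dots,s'_k\in S$, and add $(s'_i-s'_{i+1})\cdot q'$ to $x_i$, with indices modulo $k$.

\emph{The local sets.} Let $q\in B_j^d$ and $s_1,\dots,s_k\in S$ be uniform, and independent of each other and of the $y_i$. Put $z_i=y_i-s_i\cdot q$ and
\[ Y_i\;=\;\{s\in S:F_i(z_i+s\cdot q)\geq1/4k\}. \]
We claim that with probability at least $\frac12$ we have $s_i\in Y_i^{\circ}$ for every $i$. First,
\[ \Prob(s_i\notin Y_i)\;=\;\Prob(F_i(y_i)<1/4k)\;\leq\;1/4k. \]
Next let $F_{i}^{q}(z)$ be the average of $F_i(z+s\cdot q)$ over $s\in S$. Given $z_i$ and $q$, the point $s_i$ has density $s\mapsto F_i(z_i+s\cdot q)/F_i^q(z_i)$ on $S$. The expected entropy of this density is
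\[ h_i\;=\;\Ent F_i-\E_q\Ent F_i^q. \]
The function $F_{i,j}=F_i*\psi_j$ is an average of translates of the $F_i^q$, so convexity and \eqref{eq8.2} give $h_1+\dots+h_k\leq h$. A density $F$ on $S$ gives mass at most $(\Ent F+\log2)/\log(1/\epsilon_1)$ to any set of size at most $\epsilon_1|S|$. \emph{The set $Y_i\setminus Y_i^{\circ}$ is determined by $z_i$ and $q$}; this is where universality is used. Therefore
\[ \sum_{i=1}^k\Prob(s_i\in Y_i\setminus Y_i^{\circ})\;\leq\;\frac{h+k}{\log(1/\epsilon_1)}\;=\;\frac14, \]
and the claim follows.

\emph{Counting at the finer scale.} When $s_i\in Y_i^{\circ}$ for all $i$, there are at least $\delta_0P^{d^2}$ tuples $(a_1,\dots,a_k)\in Y_1\times\dots\times Y_k$ with $\sum a_i=\sum s_i$. This equation holds in $\Z^d$, because $kL\leq P$. Put $u_i=a_i-s_i$, and let $U$ be the $d\times d$ matrix with rows $u_1,\dots,u_d$. Then $u_k=-(u_1+\dots+u_d)$, distinct tuples give distinct matrices, and
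\[ F_i(y_i+u_i\cdot q)\;=\;F_i(z_i+a_i\cdot q)\;\geq\;1/4k\qquad\text{for all }i. \]
There are at most $P^{d^2}$ integer matrices with entries in $(-L,L)$. By the Schwartz--Zippel lemma, at most $dP^{d^2-1}\leq\frac12\delta_0P^{d^2}$ of them are singular. Summing over the nonsingular ones, we obtain
\[ \sum_U\E\prod_{i=1}^kF_i(y_i+u_i\cdot q)\;\geq\;\tfrac14\delta_0(4k)^{-k}P^{d^2}\;=\;4c_0P^{d^2}. \]
Each such $U$ is invertible modulo $N$, since $N>d!\,P^d$. So for fixed $y_1,\dots,y_k$ the map $q\mapsto(y_i+u_i\cdot q)_{i\leq k}$ is a bijection from $G^d$ to the set of zero-sum $k$-tuples in $G^k$. As $q$ is independent of the $y_i$ and uniform on a set of density at least $b_j^d$, each expectation is at most $b_j^{-d}F_1*\dots*F_k(0)$. Hence
\begin{equation}\label{eq8.3}
F_1*\dots*F_k(0)\;\geq\;4c_0b_j^d.
\end{equation}

\emph{Removing the smoothing.} We have
\[ \mu_1*\dots*\mu_k(0)-F_1*\dots*F_k(0)\;=\;\sum_{\xi}\Big(1-\prod_{j<l\leq J}\widehat{\psi_l}(\xi)^k\Big)\prod_{i=1}^k\widehat{\mu_i}(\xi). \]
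If $\xi\in\Gamma_j$ then the first factor is at most $\eta_j$, by \eqref{eq8.1}. If $\xi\notin\Gamma_j$ then $|\widehat{\mu_1}(\xi)|\leq\eta_j$. So the sum has modulus at most
\[ \eta_j\sum_{\xi}|\widehat{\mu_2}(\xi)||\widehat{\mu_3}(\xi)|\;\leq\;\eta_j/\epsilon\;=\;c_0b_j^d. \]
Together with \eqref{eq8.3}, this shows that $1_{A_1}*\dots*1_{A_k}(0)\geq c_0\epsilon^kb_J^d$.

It remains to estimate $b_J$. Let $R_l=\max(1/b_l,C_1/\epsilon)$, where $C_1=C_1(k,h)$ is large. Since $J+1\leq(k+1)/\epsilon$, we have $1/\eta_l\leq R_l^{d+1}$ and $7/\rho_l\leq R_l^{d+2}$, and it follows that $R_{l+1}\leq2^{2^{R_l}}$. Thus $R_J\leq W(2J+\log^*(C_1/\epsilon))$. Finally $c_0\epsilon^kb_J^d\geq R_J^{-2k}\geq2^{-R_J}$, which gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
Suppose that the zero-sum $k$-tuples of $A_1,\dots,A_k\subseteq\Z/N\Z$ cannot be destroyed by removing at most $\epsilon N$ elements from each set. Take a maximal family of zero-sum $k$-tuples in which no two agree in any coordinate. It has more than $\epsilon N$ members, for otherwise we could remove their coordinates. Represent residues by integers in $\{0,\dots,N-1\}$. Then at least $\epsilon N/k$ members of the family have the same integer sum $lN$, where $0\leq l<k$.

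Subtract $lN$ from the elements of $A_k$, and reduce all $k$ sets modulo a prime $N'$ with $kN<N'\leq2kN$. A zero-sum $k$-tuple modulo $N'$ has integer sum zero, and so comes from one of the original zero-sum $k$-tuples. A uniformly random member of our subfamily satisfies the hypothesis of Proposition \ref{prop8.1} in $\Z/N'\Z$ with $\epsilon'=\epsilon/2k^2$ in place of $\epsilon$. Take $h=\max(1,4k/c)$. For small $\epsilon$ we have
\[ 2kh^{-1}\log(1/\epsilon')+\log^*(1/\epsilon')+C_0\;\leq\;c\log(1/\epsilon), \]
so there were at least $N^{k-1}/W(c\log(1/\epsilon))$ zero-sum $k$-tuples.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.3}]
Apply Theorem \ref{thm1.2} to the sets $A,A,-A$ in $\Z/2N\Z$, whose zero-sum triples correspond to the solutions of $x+y=z$ in $A$. Take $c=1/2K$, and define $\epsilon$ by $c\log(1/\epsilon)=\log^*(1/\delta)-1$. Then $W(c\log(1/\epsilon))<1/\delta$, so it suffices to remove $6\epsilon N$ elements. For small $\delta$ this is at most $e^{-K\log^*(1/\delta)}N$.
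\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.4}]
The three coordinate sets of a tricoloured sum-free set of size $m$ have exactly $m\leq N$ zero-sum triples, and at least $m$ deletions are needed to destroy them. Apply Theorem \ref{thm1.2} with $c=1/2K$ and $c\log(1/\epsilon)=\log^*N-1$. This gives $m\leq3\epsilon N$, which is at most $e^{-K\log^*N}N$ for large $N$.
\end{proof}

\section{Miscellaneous remarks}\label{sec9}

\emph{I. Bounds.} The only ineffective step in the proof of Theorem \ref{thm1.2} is Theorem \ref{thm5.1}, and any quantitative form of that theorem would give a rate. For instance, suppose that $1/\delta$ and $P_0$ could be taken there to be towers of height $O_k(\log(1/\epsilon))$. Then $C_0=O_k(h)$ in Proposition \ref{prop8.1}, and optimising $h$ would reduce the height in Theorem \ref{thm1.2} to $O_k(\sqrt{\log(1/\epsilon)})$. We do not know how to prove such a bound, still less how to obtain a tower of bounded height.

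\emph{II. All equations at once.} When $N$ is prime, one deletion serves for every linear equation in $k$ variables. Let $A^{\bullet}$ consist of those $x\in A$ for which $tx\in(tA)^{\circ}$ for more than a proportion $1-1/k$ of the nonzero residues $t$. Markov's inequality gives $|A\setminus A^{\bullet}|\leq k\epsilon N$. If $t_1,\dots,t_k$ are nonzero and $x_i\in A_i^{\bullet}$, then some $t\neq0$ has $tt_ix_i\in(tt_iA_i)^{\circ}$ for all $i$. So $t_1x_1+\dots+t_kx_k$ has at least $\delta N^{k-1}$ representations as $t_1a_1+\dots+t_ka_k$ with $a_i\in A_i$.

\emph{III. Density points.} Elek and Szegedy \cite{ES} proved removal lemmas by applying the Lebesgue density theorem to a limit object, using one coordinate system for all the sets concerned. The Ionescu Tulceas \cite{IT} showed that a locally compact group admits a translation-invariant lifting, which is a choice of density points for all measurable sets at once. Theorem \ref{thm1.5} may be viewed as a finite statement in the same spirit. We do not see how to derive it from the lifting theorem, which offers no control of how the choice varies with the set. The way in which small exceptional sets are handled in \S\ref{sec7} is closer to the proof of the finite field Nikodym maximal inequality by Ellenberg, Oberlin and Tao \cite{EOT}.

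\emph{IV. Other groups.} Our argument needs the limit group $M$ to be torsion-free, so that its dual has enough $p$-torsion for a large prime $p$. For a general finite abelian group the limit may have torsion of many different orders, and no single characteristic reaches all of it. We have not proved Theorems \ref{thm1.2} and \ref{thm1.5} in that generality. The method also says nothing about the triangle removal lemma for graphs.

\end{document}
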